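# True Group Time Profiles: Grouped Fixed Effects in Panels of Fixed Length

Claude

*Autonomous unpublished manuscript*

**Abstract.** With a fixed number of periods $T$, the Grouped Fixed-Effects (GFE) estimator converges to pseudo-true values. This article determines when the true parameters can be recovered from sequential exogeneity, with no model for the error distribution, group membership or feedback into the covariates. The covariate effects are generically identified if and only if the number of groups is below $2^T$, or below $\binom{T}{\lfloor T/2\rfloor}$ when the model has unit effects. Under slightly smaller bounds, the time profiles and group shares are also estimable at the root-$N$ rate, and the label-matched bootstrap is valid for their true values. The number of groups is estimated consistently. Finally, replacing the GFE assignment step by exactly unbiased weights gives an estimator that is correctly centred for every sufficiently large fixed $T$. As $T$ grows, however slowly relative to $N$, it becomes equivalent to the estimator that knows the groups.

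**Keywords:** Panel data, latent groups, feedback, identification, incidental parameters

**JEL codes:** C14, C23, C38

## 1 Introduction

Individuals with the same observed characteristics often follow different paths over time. The GFE model of Bonhomme and Manresa (2015) attributes this to a finite number $G$ of latent groups, each with its own time profile, and allows group membership to be related to the covariates in any way.

Most microeconomic panels have many units and few periods. In such panels a positive fraction of units is misclassified however large $N$ becomes, and the GFE estimator is generally inconsistent. Balnozan, Fiebig, Asher, Kohn and Sisson (2020) illustrate the problem. They estimate seven drawdown profiles from $N=9516$ retirees observed over $T=12$ years, and extend the bootstrap to the profiles by matching labels. As they note, the fixed-$T$ targets of such inference are pseudo-true values. Moreover, one of their covariates, the account balance, depends mechanically on past outcomes.

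This article investigates whether the true covariate effects, profiles and number of groups can be learned at fixed $T$ when such feedback is present. It obtains three results.

First, it finds how many groups $T$ periods can support. For generic identification of the covariate effects the answer is exactly $2^T-1$, or $\binom{T}{\lfloor T/2\rfloor}-1$ with unit effects. The panel length needed is therefore about $\log_2G$, and does not depend on $N$. The converse rests on a local characterisation of all the observable restrictions of the model.

Second, it gives root-$N$ estimators, a consistent choice of $G$ and a valid bootstrap, none of which classifies any unit.

Third, it modifies the GFE algorithm so that, under separation and relevance conditions of the usual kind, no upper bound on $N$ in terms of $T$ is needed.

Section 2 reviews earlier work, and Section 3 sets out the model. Section 4 develops the moment restrictions and the estimators. Section 5 states the theorems, Section 6 discusses their scope, and the Appendix contains the proofs.

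## 2 Related literature

### 2.1 Latent groups in long panels

Bonhomme and Manresa (2015) show that GFE is equivalent to least squares with known groups when $T\to\infty$ and $N$ grows at most polynomially in $T$. Dzemski and Okui (2021) allow much slower growth of $T$ in a model with group intercepts. Chetverikov and Manresa (2022) and Mugnier (2022) give computationally simpler estimators. All of these require $T$ to diverge with $N$. The fixed-$T$ theory, which follows Pollard (1982), concerns pseudo-true values; see also Nishi and Okui (2026).

### 2.2 Unobserved heterogeneity in short panels

Groups can be treated as factors and removed by linear quasi-differencing (Holtz-Eakin, Newey and Rosen, 1988; Ahn, Lee and Schmidt, 2013). This needs fewer factors than periods, and recovers only the span of the profiles.

Finite mixture methods recover the components, but use a parametric density (Deb and Trivedi, 2013), a Markov structure (Kasahara and Shimotsu, 2009), or independence across periods (Hall and Zhou, 2003). The closest results assume independence. Allman, Matias and Rhodes (2009) obtain generic identification from $2\lceil\log_2G\rceil+1$ binary measurements, and Gordon, Mazaheri, Rabani and Schulman (2021) work with multilinear moments. The starting point here is that multilinear moments keep their structure when the errors are only martingale differences.

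With one group and unit effects, the restrictions below include those of Arellano and Bond (1991) and the basic quadratic restrictions of Ahn and Schmidt (1995). Bonhomme, Dano and Graham (2025) characterise feedback-robust moments when the outcome density is parametric, and Bonhomme (2025) surveys the area.

Several other devices are borrowed. Covariates that shift mixing weights appear in Henry, Kitamura and Salanié (2014). Kasahara and Shimotsu (2014) count components through a matrix rank. Kileel and Pereira (2019) use the trisecant lemma for tensor decomposition. Majority voting is a standard way of reducing error probabilities.

## 3 Model and data

The units $i=1,\dots,N$ are independent and identically distributed, and are observed for $T\ge2$ periods. The model is

$$y_{it}=x_{it}'\theta+c_i+\alpha_{g_it}+v_{it},\qquad g_i\in\{1,\dots,G\},\tag{1}$$

with $x_{it}\in\mathbb R^K$ and $K\ge1$. *Without unit effects*, $c_i=0$, and each profile $\alpha_g$ has $r=T$ free entries. *With unit effects*, $c_i$ is unrestricted, $\alpha_{g1}=0$ is a normalisation, and $r=T-1$. The subscript $i$ is dropped where possible.

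Call $\omega=(g_i,c_i)$ the unit's type. Let $H_t$ be the history $(x_1,\dots,x_t,y_1,\dots,y_{t-1})$, and let $H_{T+1}$ be all the unit's data. The maintained assumption is sequential exogeneity:

$$E[v_t\mid H_t,\omega]=0,\qquad t=1,\dots,T.\tag{2}$$

The variance and shape of the errors, and the law of the covariates, may depend on the type and the whole past. The data have finite moments of order $2T$, except in Theorem 3, which has its own moment condition.

A *structure* is a parameter $(\theta,\alpha)$ together with a joint law of data and type satisfying (1) and (2). Empty groups are allowed. A feature is *identified* if it is the same, up to labels, in all structures with at most $G$ groups that generate the same law of the data. Since a group can always be duplicated, $G$ is called identified if no structure with fewer groups generates that law.

Let $\lambda$ be the uniform distribution on $\{1,\dots,G\}$. With unit effects, take its product with a fixed distribution for $c$ that has bounded, infinite support. A structure is *regular* if the data are bounded and, for some $\epsilon>0$:

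- $\operatorname{Var}(y_t\mid H_t)\ge\epsilon$ for all $t$;
- the $\lambda$-density of $\omega$ given the data lies in $[\epsilon,1/\epsilon]$.

In a regular structure, no unit can be classified with certainty.

## 4 Methodology

### 4.1 Multilinear moments

Write $u=y-X\theta\in\mathbb R^T$ for the residual vector. A polynomial is *multilinear* if it has degree at most one in each variable.

**Lemma 1.** *If $q$ is multilinear and depends only on $u_t,\dots,u_T$, then $E[q(u)\mid H_t,\omega]=q(\alpha_{g_i}+c_i\mathbf 1)$.*

For example, with two groups and no unit effects, $(u_1-\alpha_{11})(u_2-\alpha_{22})$ has mean zero in both groups. Using this restriction requires no knowledge of a unit's group.

Call a polynomial *admissible* if it is multilinear and, when there are unit effects, satisfies $q(u+c\mathbf 1)=q(u)$ for all $c$. The admissible polynomials form a space of dimension

$$D=2^T\ \text{ without unit effects},\qquad D=\binom{T}{\lfloor T/2\rfloor}\ \text{ with unit effects};$$

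see Lemma 2. Let $\nu(u)\in\mathbb R^D$ list a basis, beginning with the constant 1 and the $r$ linear polynomials $u_t$ or $u_t-u_1$.

Partition $\mathbb R^K$ into $L$ Borel cells with non-empty interiors. Let $\chi\in\{0,1\}^L$ indicate the cell containing $x_1$, and define the $D\times L$ matrix

$$M(\vartheta)=E[\nu(y-X\vartheta)\chi'].$$

By Lemma 1,

$$M(\theta)=\Lambda(\alpha)\Pi,\qquad \Lambda(\alpha)=[\nu(\alpha_1),\dots,\nu(\alpha_G)],\qquad \Pi_{gl}=\Pr(g_i=g,\ \chi_l=1).\tag{3}$$

Hence $M$ has rank at most $G$ at the true covariate effects.

Let $V$ be the column space of $\Lambda(\alpha)$, and let $\dot\nu$ be the Jacobian of $\nu$ on the profile space $\mathbb R^r$. The following conditions are used.

- **(P1)** $\Lambda(\alpha)$ has rank $G$.
- **(P2)** For $a,h\in\mathbb R^r$: $\nu(a)\in V$ only if $a\in\{\alpha_1,\dots,\alpha_G\}$, and $\dot\nu(\alpha_g)h\in V$ only if $h=0$.
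- **(R1)** $\Pi$ has rank $G$, and $\operatorname{rank}M(\vartheta)>G$ for all $\vartheta\ne\theta$.
- **(R2)** For $\delta\ne0$, the derivative $\dot M_\delta$ of $M$ at $\theta$ in direction $\delta$ does not map $\ker\Pi$ into $V$.

Theorem 1 shows when they hold.

### 4.2 Completeness of the restrictions

Let $\phi_t(u)$ list all multilinear monomials in $u_t,\dots,u_T$, including 1. Let $V_t(\alpha)$ be the span of the vectors $\phi_t(\alpha_g+c\mathbf 1)$ over all $g$ and $c$, where $c=0$ without unit effects. Lemma 1 gives

$$E[\phi_t(y-X\theta)\mid H_t]\in V_t(\alpha)\quad\text{almost surely},\qquad t=1,\dots,T.\tag{4}$$

Near a regular structure, the model implies nothing else.

**Proposition 1.** *Let a regular structure have parameter $(\theta,\alpha)$ and data law $P$. There is $\eta>0$ with the following property. Suppose that $(\theta^*,\alpha^*)$ is within $\eta$ of $(\theta,\alpha)$, that $|dP^*/dP-1|\le\eta$, and that $\dim V_t(\alpha^*)=\dim V_t(\alpha)$ for all $t$. Then $P^*$ is generated by a structure with parameter $(\theta^*,\alpha^*)$ if and only if (4) holds for $(P^*,\theta^*,\alpha^*)$.*

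Locally, the latent group model is thus a finite system of sequential moment restrictions of the kind studied by Chamberlain (1992).

### 4.3 Estimation and selection of $G$

Let $\widehat M$ be the sample analogue of $M$. Let $Q_k(\vartheta)$ be the sum of the squared singular values of $\widehat M(\vartheta)$ beyond the $k$ largest. Take compact sets $\Theta$ and $\mathcal A$ whose interiors contain $\theta$ and the profiles, respectively. Define

$$\widehat G=\min\Big\{k:\min_{\Theta}Q_k\le N^{-1/2}\Big\},\qquad \widehat\theta\in\arg\min_{\Theta}Q_{\widehat G}.$$

Then let $(\widehat\alpha,\widehat\Pi)$ minimise the Frobenius norm $\|\widehat M(\widehat\theta)-\Lambda(a)\Pi^*\|$ over $a\in\mathcal A^{\widehat G}$ and $\Pi^*\in[-1,2]^{\widehat G\times L}$.

The bootstrap resamples units and holds $\widehat G$ fixed. Following Balnozan et al. (2020), each replicate is relabelled to minimise the total Euclidean distance between its profiles and the original estimates.

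### 4.4 An unbiased assignment step

The second estimator is intended for longer panels with known $G\ge2$. Put $n=T-m$, and split the last $m$ periods into two parts, $\mathcal T_1$ and $\mathcal T_2$. Split each part into $5(G-1)$ blocks, arranged as $G-1$ sets of five. Blocks need not be intervals.

For a block $S$, let $\langle a,b\rangle_S=\sum_{t\in S}a_tb_t$. With unit effects, first centre $a$ and $b$ within $S$. Define

$$\ell^S_{gh}=\frac{\langle u-\alpha_h,\alpha_g-\alpha_h\rangle_S}{\langle\alpha_g-\alpha_h,\alpha_g-\alpha_h\rangle_S},\qquad \operatorname{Maj}(s_1,\dots,s_5)=\sum_{\substack{I\subset\{1,\dots,5\}\\|I|\ge3}}\ \prod_{j\in I}s_j\prod_{j\notin I}(1-s_j).$$

Allot the sets of five blocks in $\mathcal T_k$ to the groups $h\ne g$, one set each, and form

$$\prod_{h\ne g}\operatorname{Maj}\big(\ell^S_{gh}:S\text{ allotted to }h\big).$$

Let $w_g^{(k)}$ be the average of this product over all allotments. It is an admissible polynomial in $u$, equal to 1 at $\alpha_g$ and to 0 at the other profiles. At the true parameter, Lemma 1 therefore gives

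$$E[w^{(k)}_{ig}\mid H_{n+1},\omega]=1\{g_i=g\}.\tag{5}$$

The weights can be negative. Put $w_{igt}=w^{(2)}_{ig}$ for $t\in\mathcal T_1$, and $w_{igt}=w_{ig}^{(1)}$ otherwise.

With unit effects, a dot over $y$, $x$, $u$, $v$ or $\alpha$ denotes subtraction of its mean over $t\le n$. Without unit effects, the dot has no effect. The target is $\beta=(\theta,\dot\alpha)$.

Let $z_t\in\mathbb R^K$, $t\le n$, be functions of $H_{n+1}$ with $E\sum_{t\le n}z_t\dot v_t=0$. Without unit effects, one can take $z_t=x_t$. With them, one can choose $z$ so that the sum equals $\sum_{t<n}x_t(v_{t+1}-v_t)$.

The algorithm starts from the GFE estimator, the global least-squares minimiser for (1). It computes the weights at the current parameter value, and updates that value to the solution $(\vartheta,a)$ of the linear equations

$$\begin{aligned}&\frac1N\sum_i w_{igt}(\dot y_{it}-\dot x_{it}'\vartheta-a_{gt})=0\quad\text{for all }g,t,\\&\frac1{Nn}\sum_{i,g}\sum_{t\le n}w_{igt}z_{it}(\dot y_{it}-\dot x_{it}'\vartheta-a_{gt})=0.\end{aligned}\tag{6}$$

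The *oracle* $\widetilde\beta$ solves (6) with the true indicators $w^\circ_{igt}=1\{g_i=g\}$.

## 5 Main results

### 5.1 The number of groups that $T$ periods identify

Fix $(\theta,\alpha)$. A property is *generic* in a class of structures if it holds whenever a certain polynomial in finitely many moments of the data is non-zero, and that polynomial does not vanish on the whole class. In a convex class, the property then fails at only finitely many points of the segment joining any structure to one at which the polynomial is non-zero.

The genericity statement below applies to the class of all structures with parameter $(\theta,\alpha)$, and to the class of regular ones. It also applies to either class under the restriction that the first covariate is $y_{t-1}$, provided some other covariate has a non-zero coefficient.

**Theorem 1.** *Let $L\ge G+K+1$. For Lebesgue-almost every $\alpha\in\mathbb R^{rG}$ and every $\theta$:*

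*(a) If $G<D$, then (P1) holds, and (R1) and (R2) hold generically. Under (P1) and (R1), $\theta$ and $G$ are identified.*

*(b) If $G<D-r$, then (P2) also holds. Under (P1), (P2) and (R1), the profiles and $\Pi$ are identified.*

*(c) If $G\ge D$, then at every regular structure, all parameters in a neighbourhood of $(\theta,\alpha)$ are compatible with the law of the data.*

*(d) Suppose that $G>D-r$, and that either there are no unit effects or $T$ is even. Then at every regular structure a continuum of profiles is compatible with the law of the data, even if $\theta$ is known.*

**Table 1.** Largest $G$ covered by Theorem 1(a) and (b).

| $T$ | 4 | 5 | 6 | 8 | 12 |
|---|---|---|---|---|---|
| No unit effects: covariate effects | 15 | 31 | 63 | 255 | 4095 |
| No unit effects: profiles | 11 | 26 | 57 | 247 | 4083 |
| Unit effects: covariate effects | 5 | 9 | 19 | 69 | 923 |
| Unit effects: profiles | 2 | 5 | 14 | 62 | 912 |

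In particular, seven groups with unit effects are generically identified from six periods.

The conditions on the profiles can also be verified directly. Without unit effects, (P1) and (P2) hold whenever $T\ge G$ and the profiles take distinct values in each period (Lemma 3).

### 5.2 Inference at fixed $T$

**Theorem 2.** *Fix a structure satisfying (P1), (R1) and (R2), and let $N\to\infty$. For the estimators of Section 4.3, $\Pr(\widehat G=G)\to1$, and $\sqrt N(\widehat\theta-\theta)$ has a centred normal limit. If (P2) also holds then, after relabelling, $\sqrt N(\widehat\theta-\theta,\widehat\alpha-\alpha,\widehat\Pi-\Pi)$ has a centred normal limit. The bootstrap of Section 4.3 estimates these limit laws consistently.*

The theorem applies equally when $H_1$ and the cells include other variables for which (2) remains true, such as fixed characteristics or earlier outcomes. This is useful when $x_1$ says little about group membership. The matrix $\Pi$ then gives the composition of the true groups in terms of those variables.

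### 5.3 Oracle equivalence without an upper bound on $N$

Now $T$, $m$ and the structure may vary with $N$. Assume the following for fixed constants $\kappa>0$ and $C_0$.

- **(A1)** $\Pr(g_i=g)\ge\kappa$ and $|\alpha_{gt}|\le C_0$. The moments of order $10G$ of $x_t$, $z_t$ and $v_t$ are at most $C_0$.
- **(A2)** $\langle\alpha_g-\alpha_h,\alpha_g-\alpha_h\rangle_S\ge\kappa m$ for every block $S$ and all $g\ne h$.
- **(A3)** The smallest singular value of $n^{-1}\sum_{t\le n}E\operatorname{Cov}(z_t,\dot x_t\mid g_i)$ is at least $\kappa$.
- **(A4)** With probability tending to one, for every $\delta$ and every assignment $\gamma$ of units to $G$ groups, regressing $x_{it}'\delta$ on dummies for $(g_i,\gamma_i,t)$ leaves a residual sum of squares of at least $\kappa NT|\delta|^2$. Unit dummies are included when there are unit effects.

Condition (A4) is a version of the relevance condition of Bonhomme and Manresa (2015), and is used only for the starting value. Define the norms

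$$|a|_*^2=\frac1n\sum_{t\le n}|a_t|^2+\frac1m\sum_{t>n}|a_t|^2,\qquad\|(\vartheta,a)\|^2=|\vartheta|^2+\sum_g|a_g|_*^2 .$$

**Theorem 3.** *There is $m_0$, depending only on $(G,K,\kappa,C_0)$, such that the following holds under (1), (2) and (A1)–(A4). Let $N\to\infty$, $T/N\to0$ and $\max(m_0,\sqrt T)\le m\le T/2$. With probability tending to one, the algorithm of Section 4.4 converges geometrically to a limit $\widehat\beta$. After relabelling,*

$$\|\widetilde\beta-\beta\|=O_p\Big(\frac1{\sqrt N}\Big),\qquad\|\widehat\beta-\widetilde\beta\|=O_p\Big(\frac1{m\sqrt N}\Big).\tag{7}$$

*(a) If $T$, the blocks, the instruments and the structure are fixed, then $\sqrt N(\widehat\beta-\beta)$ has a centred normal limit.*

*(b) If $m/\sqrt T\to\infty$, then $\sqrt{NT}(\widehat\theta-\widetilde\theta)\to_p0$ and $\sqrt N\|\widehat\beta-\widetilde\beta\|\to_p0$.*

*(c) Suppose in addition to the condition in (b) that $m/T\to0$, that there are no unit effects, and that $z_t=x_t$. Then $\sqrt{NT}(\widehat\theta-\theta^\circ)\to_p0$, where $\theta^\circ$ is least squares on all $T$ periods with known groups.*

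Part (c) is the equivalence that Bonhomme and Manresa (2015) obtain for GFE, but here $N$ may be an arbitrarily fast-growing function of $T$. Theorem 3 involves no genericity.

## 6 Discussion

### 6.1 Implications for applied work

Estimating the time profiles does not require consistent classification of the units. Under the conditions of Theorem 2, bootstrap intervals concern the profiles in the economic model, and $G$ can be chosen by a consistent rule.

Serial correlation of known finite range $p$ can be accommodated. If $E[v_t\mid x_t,H_{t-p},\omega]=0$, then the panel formed from every $(p+1)$th period satisfies (2).

### 6.2 Limitations

Assumption (2) neither contains nor is contained in the mixing assumptions of the long-panel literature. Serial correlation of unknown range is not covered.

The counts in Table 1 concern identification. Moments of high degree are noisy, and far fewer groups will be estimable at realistic sample sizes. The constant $m_0$ is not optimised, and finite-sample performance is not studied here.

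For the profiles, Theorem 1 leaves open the boundary case $G=D-r$. With unit effects and odd $T$, it leaves open the range $D-r\le G<D$. For the covariate effects there is no gap.

## 7 Appendix: Proofs

### 7.1 Moment restrictions

**Proof of Lemma 1.** It suffices to treat a monomial. If its last variable is $u_s$, the other factors are functions of $H_s$. Conditioning on $(H_s,\omega)$ replaces $u_s$ by $c_i+\alpha_{g_is}$. Repeat this for the remaining factors. By Jensen's inequality these conditional means have as many moments as $u$, so all the products are integrable. ∎

**Proof of Proposition 1.** Necessity is Lemma 1. For sufficiency, the task is to construct a conditional density of the type given the data.

Let $p_t(\omega)$ be the true $\lambda$-density of $\omega$ given $H_t$, and put $a_t(\omega)=c+\alpha_{gt}$ for $\omega=(g,c)$. Then

$$E[p_{t+1}\mid H_t]=p_t,\qquad E[u_tp_{t+1}\mid H_t]=a_tp_t,\tag{8}$$

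and the second identity is equivalent to (2).

Stars denote objects formed from $(P^*,\theta^*,\alpha^*)$. All $O(\eta)$ bounds are uniform in the data and in $\omega$. Put $\phi_{T+1}=1$, and define

$$B_tp=\int\phi_t(a^*(\omega))p(\omega)\,d\lambda,\qquad\Gamma_t=\int\phi_t(a^*)\phi_t(a^*)'\,d\lambda,\qquad\mu_t=E^*[\phi_t(u^*)\mid H_t].$$

The ranges of $B_t$ and $\Gamma_t$ both equal $V_t(\alpha^*)$. With unit effects, this is because a polynomial in $c$ that vanishes on an infinite set is zero. By the dimension condition, the pseudo-inverse $\Gamma_t^+$ stays bounded as $\eta\to0$. Define

$$\tilde p_t=p_t+\phi_t(a^*)'\,\Gamma_t^+(\mu_t-B_tp_t).$$

By (4), $B_t\tilde p_t=\mu_t$. By Lemma 1 and boundedness, $\mu_t-B_tp_t=O(\eta)$, so $\tilde p_t=p_t+O(\eta)$.

Set $p_1^*=\tilde p_1$. Suppose that $p_t^*$ is a function of $(H_t,\omega)$ with $B_tp_t^*=\mu_t$ and $p_t^*=p_t+O(\eta)$. Put

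$$e_0=p_t^*-E^*[\tilde p_{t+1}\mid H_t],\qquad e_1=a_t^*p_t^*-E^*[u_t^*\tilde p_{t+1}\mid H_t].$$

Both are $O(\eta)$ by (8). Since $\phi_t=(\phi_{t+1},u_t\phi_{t+1})$, the two halves of the identity $B_tp_t^*=\mu_t$ say that $B_{t+1}e_0=0$ and $B_{t+1}e_1=0$.

Let $\bar u$ and $\sigma^2$ be the mean and variance of $u_t^*$ given $H_t$ under $P^*$. For small $\eta$, $\sigma^2\ge\epsilon/2$. Define

$$p^*_{t+1}=\tilde p_{t+1}+e_0+\frac{u_t^*-\bar u}{\sigma^2}\,(e_1-\bar ue_0).$$

Then $B_{t+1}p^*_{t+1}=\mu_{t+1}$ and $p^*_{t+1}=p_{t+1}+O(\eta)$. Taking conditional expectations gives the starred version of (8).

At the last step, $\int p^*_{T+1}\,d\lambda=\mu_{T+1}=1$, and $p^*_{T+1}\ge\epsilon-O(\eta)>0$. Draw the data from $P^*$, and then draw the type from $p^*_{T+1}$. This joint law satisfies (2) at $(\theta^*,\alpha^*)$. ∎

### 7.2 Conditions on the profiles

Let $\partial=\sum_t\partial/\partial u_t$.

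**Lemma 2.** *With unit effects, $D=\binom T{\lfloor T/2\rfloor}$. Suppose a multilinear $q\ne0$ vanishes on all the lines $\alpha_g+\mathbb R\mathbf 1$. Then the last non-zero term of $q,\partial q,\partial^2q,\dots$ is admissible and vanishes at every profile. If $T$ is even and $q$ is not admissible, this term has degree below $T/2$. The admissible polynomials of degree below $T/2$ form a space of dimension $\binom T{T/2-1}$.*

**Proof.** The admissible polynomials form the kernel of $\partial$. On multilinear forms of degree $k$, the map $\partial^j$ is $j!$ times the inclusion matrix between subsets of sizes $k-j$ and $k$. Such matrices have full rank (Gottlieb, 1966). So the kernel in degree $k$ has dimension $\max\{0,\binom Tk-\binom T{k-1}\}$, and summing gives both dimension formulas.

Vanishing on the lines is preserved by $\partial$, which proves the second claim. If $q$ is not admissible, the last non-zero term is $\partial f$ for some $f$ with $\partial^2f=0$. For even $T$, $\partial^2$ is injective in degree $T/2+1$, so $\partial f$ has no component of degree $T/2$. Being admissible, it has none of higher degree. ∎

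Two further facts are needed. The first follows by choosing points one at a time and noting that a non-zero polynomial is non-zero almost everywhere.

**(F)** On an $e$-dimensional space of polynomials, evaluation at $G$ points has rank $\min(G,e)$ for almost every choice of points, and the set of such choices is open.

**Trisecant lemma** (Chiantini and Ciliberto, 2002, Proposition 2.6). Let $\mathcal Y\subset\mathbb P^{D-1}(\mathbb C)$ be an irreducible variety of dimension $r$ that lies in no hyperplane. If $G<D-r$, the span of $G$ general points of $\mathcal Y$ meets $\mathcal Y$ only in those points.

**Lemma 3.** *Let $G<D$. For almost every $\alpha$, (P1) holds, and:*

*(i) if $G<D-r$, then (P2) holds;*

*(ii) if $G>D-r$, then $\{a:\nu(a)\in V\}$ contains a manifold of positive dimension through $\alpha_1$.*

*Without unit effects, (P1) and (P2) also hold whenever $T\ge G$ and $\alpha_{gt}\ne\alpha_{ht}$ for all $t$ and $g\neq h$.*

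**Proof.** (P1) follows from (F). Fix $\alpha_2,\dots,\alpha_G$ with linearly independent images under $\nu$. Let $q_0,\dots,q_j$, where $j=D-G$, be a basis of the admissible polynomials that vanish at these points.

For almost every $\alpha_1$, $q_0(\alpha_1)\neq0$ and the rational map $F=(q_1,\dots,q_j)/q_0$ has constant rank near $\alpha_1$. In that neighbourhood, $\nu(a)\in V$ is equivalent to $F(a)=F(\alpha_1)$. By the constant rank theorem, this set is a manifold of dimension at least $r-j$, with tangent space

$$\ker dF(\alpha_1)=\{h:\dot\nu(\alpha_1)h\in V\}.$$

This proves (ii).

For (i), let $\mathcal Y$ be the closure of $\nu(\mathbb C^r)$ in projective space. It is irreducible and lies in no hyperplane. Since $\nu$ contains 1 and the coordinates, it is injective into projective space, and $\dim\mathcal Y=r$. The exceptional profiles in the trisecant lemma lie in a proper complex algebraic set, whose real points have measure zero. This gives the first half of (P2). The manifold above is then a point, so its tangent space is zero. Symmetry among the groups gives the second half.

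For the last claim, take distinct periods $t_1,\dots,t_G$, and let $q=\prod_g(u_{t_g}-\alpha_{gt_g})$. This vanishes at every profile. Omitting factor $g$ gives a polynomial that vanishes at every profile except $\alpha_g$, which proves (P1). The gradient of $q$ at $\alpha_g$ is a non-zero multiple of the $t_g$th unit vector, and $t_g$ is arbitrary. This gives the second half of (P2).

If $a$ is not a profile, the sets $\{t:a_t\ne\alpha_{gt}\}$ are non-empty, and any two of them cover all $T\ge G$ periods. Hall's marriage theorem supplies distinct representatives $t_g$. For these, $q(a)\ne0$, so $\nu(a)\notin V$. ∎

### 7.3 Conditions on the law

**Lemma 4.** *If (P1) holds, $G<D$ and $L\ge G+K+1$, then (R1) and (R2) are generic in each class named in Section 5.1.*

**Proof.** Let $\mathcal C_l$ be the set of positive multiples of the polynomial maps

$$\delta\mapsto E[\nu(u-X\delta)\mid\chi_l=1],$$

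as the structure ranges over the class. Let $\mathcal W_l$ be its span, which is finite-dimensional, and put $\mathcal W=\prod_l\mathcal W_l$. Regard elements of $\mathcal W$ as $D\times L$ matrix polynomials.

Each class is closed under mixing and under conditioning on a cell. Hence $\mathcal C_l$ is a convex cone with non-empty interior in $\mathcal W_l$. For the same reason, every element of $\prod_l\mathcal C_l$ is a positive multiple of $M(\theta+\cdot)$ for some structure in the class. It therefore suffices to find a non-zero homogeneous polynomial on $\mathcal W$ outside whose zero set (R1) and (R2) hold.

*Step 1: elements of $\mathcal W_l$.* Fix $c_0$ in the support of $c$ under $\lambda$, with $c_0=0$ if there are no unit effects. Let $\mathcal X_g$ be the affine space of covariate arrays that are possible for type $(g,c_0)$ when $v=0$. Ordinarily this is $\mathbb R^{T\times K}$. With a lagged outcome, it is parametrised by $y_0$ and the other covariates.

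For $\delta\ne0$, the map $X\mapsto X\delta$ sends $\mathcal X_g$ onto $\mathbb R^T$. Only the lagged case needs comment. If $\delta$ loads on another covariate, choose that covariate period by period. Otherwise, use $y_0$ and a covariate with non-zero coefficient to steer $y_0,\dots,y_{T-1}$.

Let $f_{g,X}(\delta)=\nu(\alpha_g-X\delta)$ for $X\in\mathcal X_g$. If $x_1$ lies in cell $l$, then $f_{g,X}$ is in the closure of $\mathcal C_l$. To see this, hold the free covariates fixed, and give $\omega$ a density that is bounded above and away from zero and is concentrated near $(g,c_0)$. Given $\omega$, let the $u_t$ be independent with the required means. Give them densities on one fixed large interval that are bounded above and away from zero and are concentrated near those means. These structures are regular, and their moment maps approach $f_{g,X}$.

Since $f_{g,X}$ is polynomial in $X$ and the cell has non-empty interior, $f_{g,X}\in\mathcal W_l$ for all $X\in\mathcal X_g$ and all $l$.

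*Step 2: rank away from $\theta$.* The vectors $\nu(a)$ span $\mathbb R^D$. By Step 1, evaluation at any $\delta\ne0$ therefore maps $\mathcal W$ onto $\mathbb R^{D\times L}$. Matrices of rank at most $G$ have codimension $(D-G)(L-G)>K$. So the semialgebraic set

$$\{(\delta,F):\delta\ne0,\ F\in\mathcal W,\ \operatorname{rank}F(\delta)\le G\}$$

has dimension below $\dim\mathcal W$. The same is true of its projection on $\mathcal W$, and of the Zariski closure of that projection (Bochnak, Coste and Roy, 1998, Section 2.8). The projection is a cone, so a non-zero homogeneous polynomial vanishes on it.

*Step 3: rank at $\theta$.* Since $G<D$, some non-zero admissible $q=\zeta'\nu$ vanishes at every profile. Choose one of least degree. Its partial derivatives are admissible, have lower degree and are not all zero. Hence $\nabla q(\alpha_h)\ne0$ for some $h$.

Every $F\in\mathcal W$ satisfies $F(0)=\Lambda(\alpha)\Pi(F)$, with $\Pi(F)$ linear in $F$. Form a $(G+K)\times L$ matrix by stacking $\Pi(F)$ and the $K$ rows $\zeta'\,\partial F/\partial\delta_k(0)$. If it has full row rank, then $\Pi$ has rank $G$, and $\zeta'\dot M_\delta$ does not vanish on $\ker\Pi$ for $\delta\neq0$. Since $\zeta\perp V$, this gives (R2).

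The element $f_{g,X}$ contributes the column $(\iota_g,-X'\nabla q(\alpha_g))$, where $\iota_g$ is the $g$th unit vector. By Step 1, the differences of the vectors $X'\nabla q(\alpha_h)$, $X\in\mathcal X_h$, span $\mathbb R^K$. These columns therefore span $\mathbb R^{G+K}$, and some maximal minor is a non-zero homogeneous polynomial on $\mathcal W$. Multiply it by the polynomial from Step 2. ∎

### 7.4 Proof of Theorem 1

Lemmas 3 and 4 give the conditions in (a) and (b). Consider another structure with $G^*\le G$ groups and the same data law. By (3), $\operatorname{rank}M(\theta^*)\le G^*$. Conditions (P1) and (R1) force $\theta^*=\theta$ and $G^*=G$. The columns of $\Lambda(\alpha^*)$ are then a basis of $V$. Under (P2), $\alpha^*$ is a permutation of $\alpha$, and (3) determines $\Pi$.

For (c), (F) shows that no non-zero admissible polynomial vanishes at all the profiles, and that this persists for $\alpha^*$ near $\alpha$. So $V_1(\alpha^*)$ is the whole space, by Lemma 2 if there are unit effects. The same holds for its coordinate projections $V_t(\alpha^*)$. Thus (4) is vacuous, and Proposition 1 applies with $P^*=P$.

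For (d), it remains to treat $G<D$. Move $\alpha_1$ slightly along the manifold in Lemma 3(ii). This leaves $V$ unchanged. Without unit effects, $V_1$ is then unchanged too.

With unit effects and even $T$,

$$G\ge D-T+2\ge\binom T{T/2-1},$$

because the Catalan number $\binom T{T/2}-\binom T{T/2-1}$ is at least $T-2$. By (F), no non-zero admissible polynomial of degree below $T/2$ vanishes at all the profiles, before or after the move. By Lemma 2, every multilinear polynomial vanishing on the lines is then admissible. Hence $V$ determines $V_1$, which is again unchanged.

In both cases all the $V_t$ are unchanged. So (4) still holds, and Proposition 1 applies with $P^*=P$ and $\theta^*=\theta$. ∎

### 7.5 Proof of Theorem 2

The coefficients of the matrix polynomial $\widehat M$ form a sample mean $\widehat\mu$ with finite variance and expectation $\mu_0$. Thus $\widehat M\to_pM$ uniformly on $\Theta$. By (P1), (R1) and compactness, the $G$th singular value of $M$ is bounded away from zero on $\Theta$. Also

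$$Q_G(\theta)\le\|\widehat M(\theta)-M(\theta)\|^2=O_p(1/N).$$

Hence $\Pr(\widehat G=G)\to1$.

The following standard argument is used twice. Suppose $\|F(\mu,\tau)\|^2$ is continuous, with $\tau$ in a compact set, and that at $\mu_0$ it has a unique zero $\tau_0$, which is interior. Suppose also that $F$ is smooth near $(\mu_0,\tau_0)$, with injective derivative in $\tau$. Minimisers then converge to $\tau_0$ as $\mu\to\mu_0$, and the Hessian in $\tau$ is positive definite there. By the implicit function theorem, the minimiser is a smooth function of $\mu$ near $\mu_0$.

For $\widehat\theta$, take $F$ to be the moment matrix minus its best rank-$G$ approximation. This is smooth near the truth, where the $G$th singular value is positive and the next is zero. Its derivative in direction $\delta$ is $\mathsf P_{V^\perp}\dot M_\delta\mathsf P_{\ker\Pi}$, where $\mathsf P$ denotes orthogonal projection. Condition (R2) gives injectivity, and (R1) gives uniqueness.

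For $(\widehat\alpha,\widehat\Pi)$, the zero is unique up to labels by Section 7.4. A direction $(da,d\Pi)$ in the kernel of the derivative satisfies

$$[\dot\nu(\alpha_1)da_1,\dots,\dot\nu(\alpha_G)da_G]\,\Pi+\Lambda(\alpha)\,d\Pi=0.$$

Multiplying by a right inverse of $\Pi$ gives $\dot\nu(\alpha_g)da_g\in V$ for each $g$. So $da=0$ by (P2), and then $d\Pi=0$ by (P1).

With probability tending to one, the relabelled estimator is therefore a fixed smooth function of $\widehat\mu$, whose value at $\mu_0$ is the true parameter. A bootstrap replicate is, up to labels, the same function of the bootstrap mean. The true profiles are distinct, so label matching selects the corresponding labelling with probability tending to one. The central limit theorem, the bootstrap for sample means and the delta method complete the proof. ∎

### 7.6 Proof of Theorem 3

Constants $C$ depend only on $(G,K,\kappa,C_0)$. Bounds involving sample averages hold with probability tending to one, by Chebyshev's inequality.

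*Step 1: the starting value.* With unit effects, demean all arrays over the $T$ periods in this step. Let $\mathbf v$, $A$ and $\widehat A$ be the $N\times T$ arrays of errors, true profiles and fitted GFE profiles. Let $\delta$ be the GFE error in $\theta$, let $\mathbf x\delta$ be the array $(x_{it}'\delta)$, and put $\Delta=\mathbf x\delta+\widehat A-A$.

Least squares gives $\|\Delta\|_F^2\le2\langle\mathbf v,\Delta\rangle$. By (A4), $\kappa NT|\delta|^2\le\|\Delta\|_F^2$, and hence $\|\widehat A-A\|_F\le C\|\Delta\|_F$.

For one unit, before demeaning, $\sum_tx_tv_t$ and $T\bar x\bar v$ have $L^2$ norms at most $C\sqrt T$, by (2) and Burkholder's inequality. So $|\langle\mathbf v,\mathbf x\delta\rangle|\le CN\sqrt T|\delta|$. Since $\widehat A-A$ has rank at most $2G$, it follows that

$$\|\Delta\|_F\le C\big(\sqrt N+\|\mathbf v\|_{\rm op}\big).$$

Demeaning does not increase the operator norm. Before demeaning, $E[vv']$ is diagonal and bounded, and $\mathbf v'\mathbf v/N$ differs from it by $O_p(T/\sqrt N)=o_p(m)$ in Frobenius norm. Therefore $\|\Delta\|_F^2/N\le C+o_p(m)$.

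Each true group has at least $\kappa N/(2G)$ members in a single fitted group. The profile of that fitted group is thus within squared Euclidean distance $C+o_p(m)$ of the true one. For large $m_0$, (A2) makes this matching one-to-one. Recentring the profiles over $t\le n$ multiplies their $|\cdot|_*$ errors by at most a constant. After relabelling,

$$\|\beta^{\rm GFE}-\beta\|^2\le C/m+o_p(1).\tag{9}$$

Relabelling does not affect the algorithm, because the weights average over all allotments.

*Step 2: the weights.* Let $\ell_i(b)$ collect the ratios $\ell^S_{gh}$ for unit $i$ at parameter $b$. Let $\ell_i^\circ$ be their value at $b=\beta$ when $v_i=0$. This is bounded and depends only on $g_i$. Setting $z_t=0$ for $t>n$, put

$$R_i=1+|\dot x_i|_*+|z_i|_*+|\dot v_i|_*+\sqrt m\,|\ell_i(\beta)-\ell_i^\circ|.$$

Each entry of $\ell_i(\beta)-\ell_i^\circ$ is a sum of at most $m$ of the $v_{it}$, with coefficients bounded by $C/m$. Burkholder's and Jensen's inequalities give $ER_i^{10G}\le C$.

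Fix a small $\rho$, and take $m_0\ge\rho^{-2}$. For $s\le\rho$, write $\varepsilon_s=m^{-1/2}+s$. On the ball $\|b-\beta\|\le s$, the denominators of the ratios exceed $\kappa m/4$. So $\ell_i$ is $CR_i$-Lipschitz there, and $|\ell_i(b)-\ell_i^\circ|\le CR_i\varepsilon_s$.

The polynomial $\operatorname{Maj}$ has no terms of degree below three, and it satisfies

$$1-\operatorname{Maj}(s_1,\dots,s_5)=\operatorname{Maj}(1-s_1,\dots,1-s_5).$$

If $g_i=g$, all arguments of $w_g^{(k)}$ equal 1 at $\ell_i^\circ$. If $g_i=h\ne g$, the five arguments of factor $h$ equal 0. In either case, $w^{(k)}_{ig}-1\{g_i=g\}$ is a polynomial in $\ell_i-\ell_i^\circ$ with bounded coefficients, whose terms have degrees between 3 and $d=5(G-1)$.

Write $w_i$ for the vector of the $2G$ weights of unit $i$. For $b$ and $b'$ in the ball,

$$|w_i(b)-w_i^\circ|\le CR_i^d\varepsilon_s^3,\qquad|w_i(b)-w_i(b')|\le CR_i^d\varepsilon_s^2\|b-b'\|.\tag{10}$$

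*Step 3: contraction.* Write (6) as $J(w)(b^+-\beta)=\psi(w)$, where $b^+$ is the update and $\psi(w)$ is the left side of (6) evaluated at $\beta$. Give the space of equations the same norm as the parameters. Both $J(w)$ and $\psi(w)$ are sample averages of terms that are linear in $w_i$, with norm at most $C|w_i|R_i^2$.

Consider $w=w^\circ$. The first equations in (6) express each profile as a group mean. Substituting them leaves a $K\times K$ system whose matrix is the sample analogue of the one in (A3). The group shares are at least $\kappa/2$, and the group means of $z_i$ and $\dot x_i$ are consistent in $|\cdot|_*$. Hence $\|J(w^\circ)^{-1}\|\le C$.

The summands of $\psi(w^\circ)$ have mean zero and bounded second moment in a Hilbert norm. So $\psi(w^\circ)=O_p(N^{-1/2})$, which proves the first half of (7).

Since $2(d+2)\le10G$, the sample mean of $R_i^{d+2}$ is at most $C$. By (10), $J(w(b))$ and $\psi(w(b))$ are within $C\varepsilon_s^3$ of their values at $w^\circ$, and are $C\varepsilon_s^2$-Lipschitz, on the ball of radius $s$. This holds simultaneously for all $s\le\rho$. The update map $\Phi(b)=\beta+J(w(b))^{-1}\psi(w(b))$ therefore satisfies

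$$\|\Phi(b)-\beta\|\le C\varepsilon_s^3+o_p(1),\qquad\|\Phi(b)-\Phi(b')\|\le C\varepsilon_s^2\|b-b'\|.\tag{11}$$

Choose $\rho$ so that $C(2\rho)^3\le\rho/2$ and $C(2\rho)^2\le1/2$. Then increase $m_0$ so that, by (9), the starting value lies in the ball of radius $\rho$. The map $\Phi$ is a contraction of this ball into itself, and the iterates converge geometrically to its fixed point $\widehat\beta$.

*Step 4: absence of bias.* The summands of $\psi(w(\beta))$ have mean exactly zero.

For a profile equation, $w_{igt}$ involves neither period $t$ nor any period up to $n$. So $w_{igt}(\dot u_{it}-\dot\alpha_{gt})$ is an admissible polynomial. It vanishes at every profile, and Lemma 1 applies.

For the last equation, condition on $(H_{n+1},\omega)$ and use (5). The mean becomes $n^{-1}E\sum_{t\le n}z_t\dot v_t=0$.

By (10) with $s=0$, the difference $\psi(w(\beta))-\psi(w^\circ)$ is thus an average of independent centred terms with second moments at most $Cm^{-3}$. Also $\|J(w(\beta))-J(w^\circ)\|\le Cm^{-3/2}$. Hence

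$$\|\Phi(\beta)-\widetilde\beta\|=O_p(m^{-3/2}N^{-1/2}).$$

Contraction gives $\|\widehat\beta-\beta\|\le2\|\Phi(\beta)-\beta\|=O_p(N^{-1/2})$. Applying (11) with $s=\|\widehat\beta-\beta\|$ gives

$$\|\widehat\beta-\Phi(\beta)\|=O_p\big((m^{-1}+N^{-1})N^{-1/2}\big).$$

Since $m\le N$ eventually, this proves (7), and (b) follows.

*Step 5: parts (a) and (c).* For (a), $\widehat\beta$ is a root-$N$ consistent zero of the sample average

$$\Psi_N(b)=\psi(w(b))-J(w(b))(b-\beta).$$

Its summands are smooth near $\beta$. They and their first two derivatives are bounded by a multiple of $R_i^{d+2}$, and they have mean zero at $\beta$. By Step 3, the derivative of $\Psi_N$ at $\beta$ is within $C/m$ of $-J(w^\circ)$. Its limit is therefore invertible for large $m_0$. A Taylor expansion and the central limit theorem give (a).

For (c), let $\tilde x_{it}$ be the deviation of $x_{it}$ from its true group's sample mean in period $t$. Put

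$$\Omega_k=\sum_{t\le k}\sum_i\tilde x_{it}\tilde x_{it}',\qquad\xi_k=\sum_{t\le k}\sum_i\tilde x_{it}v_{it}.$$

Then $\widetilde\theta-\theta=\Omega_n^{-1}\xi_n$ and $\theta^\circ-\theta=\Omega_T^{-1}\xi_T$. By (2) and independence across units, $\xi_k$ is a martingale whose increments have second moments at most $CN$. So $\xi_n=O_p(\sqrt{NT})$ and $\xi_T-\xi_n=O_p(\sqrt{Nm})$.

The smallest eigenvalue of $\Omega_n$ is at least $\kappa Nn/2$, and $\Omega_T-\Omega_n$ is positive semidefinite and $O_p(Nm)$. Therefore $\sqrt{NT}(\widetilde\theta-\theta^\circ)=O_p(\sqrt{m/T})$. Together with (b), this proves (c). ∎

## References

Ahn, S. C., Lee, Y. H., & Schmidt, P. (2013). Panel data models with multiple time-varying individual effects. *Journal of Econometrics, 174*, 1–14.

Ahn, S. C., & Schmidt, P. (1995). Efficient estimation of models for dynamic panel data. *Journal of Econometrics, 68*, 5–27.

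Allman, E. S., Matias, C., & Rhodes, J. A. (2009). Identifiability of parameters in latent structure models with many observed variables. *Annals of Statistics, 37*, 3099–3132.

Arellano, M., & Bond, S. (1991). Some tests of specification for panel data. *Review of Economic Studies, 58*, 277–297.

Balnozan, I., Fiebig, D. G., Asher, A., Kohn, R., & Sisson, S. A. (2020). Hidden group time profiles: Heterogeneous drawdown behaviours in retirement. arXiv:2009.01505.

Bochnak, J., Coste, M., & Roy, M.-F. (1998). *Real algebraic geometry*. Springer.

Bonhomme, S. (2025). Back to feedback: Dynamics and heterogeneity in panel data. arXiv:2512.17576.

Bonhomme, S., Dano, K., & Graham, B. S. (2025). Moment restrictions for nonlinear panel data models with feedback. arXiv:2506.12569.

Bonhomme, S., & Manresa, E. (2015). Grouped patterns of heterogeneity in panel data. *Econometrica, 83*, 1147–1184.

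Chamberlain, G. (1992). Comment: Sequential moment restrictions in panel data. *Journal of Business & Economic Statistics, 10*, 20–26.

Chetverikov, D., & Manresa, E. (2022). Spectral and post-spectral estimators for grouped panel data models. arXiv:2212.13324.

Chiantini, L., & Ciliberto, C. (2002). Weakly defective varieties. *Transactions of the American Mathematical Society, 354*, 151–178.

Deb, P., & Trivedi, P. K. (2013). Finite mixture for panels with fixed effects. *Journal of Econometric Methods, 2*, 35–51.

Dzemski, A., & Okui, R. (2021). Convergence rate of estimators of clustered panel models with misclassification. *Economics Letters, 203*. arXiv:2008.04708.

Gordon, S. L., Mazaheri, B., Rabani, Y., & Schulman, L. J. (2021). Source identification for mixtures of product distributions. arXiv:2012.14540.

Gottlieb, D. H. (1966). A certain class of incidence matrices. *Proceedings of the American Mathematical Society, 17*, 1233–1237.

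Hall, P., & Zhou, X.-H. (2003). Nonparametric estimation of component distributions in a multivariate mixture. *Annals of Statistics, 31*, 201–224.

Henry, M., Kitamura, Y., & Salanié, B. (2014). Partial identification of finite mixtures in econometric models. *Quantitative Economics, 5*, 123–144.

Holtz-Eakin, D., Newey, W., & Rosen, H. S. (1988). Estimating vector autoregressions with panel data. *Econometrica, 56*, 1371–1395.

Kasahara, H., & Shimotsu, K. (2009). Nonparametric identification of finite mixture models of dynamic discrete choices. *Econometrica, 77*, 135–175.

Kasahara, H., & Shimotsu, K. (2014). Non-parametric identification and estimation of the number of components in multivariate mixtures. *Journal of the Royal Statistical Society B, 76*, 97–111.

Kileel, J., & Pereira, J. M. (2019). Subspace power method for symmetric tensor decomposition. arXiv:1912.04007.

Mugnier, M. (2022). A simple and computationally trivial estimator for grouped fixed effects models. arXiv:2203.08879.

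Nishi, M., & Okui, R. (2026). Inference methods for unit-specific coefficients in panel data models with latent group structure. arXiv:2606.22035.

Pollard, D. (1982). A central limit theorem for k-means clustering. *Annals of Probability, 10*, 919–926.
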